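\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{dsfont}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\one}{\mathds{1}}

\begin{document}

\title[Stationary sums conditioned to stay positive]
{On penalisation results for sums of stationary sequences conditioned to stay positive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the partial sums of a stationary ergodic sequence on the event that they stay above a fixed level up to time $n$. We assume only a finite second moment, a nonzero asymptotic variance, and the projective condition of Maxwell and Woodroofe, which holds for all martingale differences. For almost every past and for every level, the probability of this event, multiplied by $\sqrt n$, converges to a harmonic function, and the conditioned path converges after scaling to the Brownian meander. The conditioned laws, and a larger family of penalised laws, converge to limits which are described by a single $\sigma$-finite measure. No spectral gap, rate of mixing or moment of order larger than two is needed. The proof follows the last-passage scheme used by Najnudel and Nikeghbali for one-dimensional diffusions.
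\end{abstract}

\maketitle

\section{Introduction}

Let $(\xi_k)$ be centred, square-integrable random variables, and for real $x$, let
$$S_n:=\xi_1+\dots+\xi_n,\qquad \tau_x:=\inf\{n\geq 1,\ x+S_n\leq 0\}.$$
When the $\xi_k$ are independent and identically distributed with variance $\sigma^2>0$, three classical results describe the walk on the rare event $\{\tau_x>n\}$, for $x\geq 0$ (see \cite{Koz}, \cite{BD}, \cite{Ig}, \cite{Bo}). Its probability is equivalent to $\sqrt{2/\pi}\,V(x)/(\sigma\sqrt n)$, where $V$ is harmonic for the killed walk. The conditional law of the first steps converges to the Doob transform by $V$. The whole path, suitably scaled, converges to the Brownian meander.

Donsker's theorem remains true when independence is replaced by stationarity, ergodicity and a martingale approximation. To our knowledge, it has remained open whether the three results above hold under the same hypotheses, even for bounded martingale differences. The available results for dependent increments are of the following kinds:
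\begin{itemize}
\item Exact asymptotics are known under strong quantitative assumptions. Following the approach of Denisov and Wachtel \cite{DW}, they were proved for Markov walks with a spectral gap and moments of order larger than two by Grama, Lauvergnat and Le Page \cite{GLL}, for products of random matrices with an exponential moment by Grama, Le Page and Peign\'e \cite{GLP}, and for H\"older observables of hyperbolic systems by Grama, Quint and Xiao \cite{GQX}.
\item For general stationary increments, Aurzada, Guillotin-Plantard and P\`ene \cite{AGP} compare the survival probability with the expected maximum divided by $n$. Their lower bound loses an unbounded factor unless the increments are bounded on one side, and their general theory gives an equivalent only for symmetric nearest-neighbour paths.
\item For continuous martingales, the tail of the quadratic variation at the exit time is known (see Elworthy, Li and Yor \cite{ELY}). This concerns a random clock, not the deterministic one.
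\end{itemize}
\noindent
Outside the diffusive regime, sharp asymptotics were recently obtained for rough fractional Brownian motion by M\"onch \cite{Mo}.

The difficulty is that $\{\tau_x>n\}$ has probability of order $n^{-1/2}$, whereas the ergodic theorem and the invariance principle come with no rate. The paths which survive could therefore all be exceptional. We show that this does not happen under the standard condition recalled below.

It is convenient to write $\xi_k=f(Y_k)$, where $(Y_k)$ is a stationary ergodic Markov chain with kernel $U$ and invariant law $\nu$. This is no restriction, since one can take $Y_k=(\xi_j)_{j\leq k}$. We write $\PP$ for the stationary law and $\PP_y$ for the law of the chain started at $y$. Square brackets denote integrals, so that $\PP[Z]$ is the expectation of $Z$.

\begin{definition}
A centred function $f\in L^2(\nu)$ satisfies the condition (MW) if
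$$\sum_{n\geq1}n^{-3/2}\,\|Uf+U^2f+\dots+U^nf\|_2<\infty.$$
\end{definition}
\noindent
The norm in this series is that of the conditional expectation of $S_n$ given the past. The condition comes from Maxwell and Woodroofe \cite{MW}. We use the following consequences, where $S_n^*:=\max_{0\leq k\leq n}|S_k|$, and $S^{(n)}\in\mathcal C([0,1])$ is the linear interpolation of the values $S^{(n)}(k/n)=S_k/(\sigma\sqrt n)$.

\begin{proposition}[Peligrad and Utev \cite{PU}, Cuny and Merlev\`ede \cite{CM}]\label{known}
Under (MW), the limit $\sigma^2:=\lim\PP[S_n^2]/n$ exists, and the family $((S_n^*)^2/n)_{n\geq1}$ is uniformly integrable under $\PP$. If $\sigma>0$, then for $\nu$-almost every $y$, the law of $S^{(n)}$ under $\PP_y$ converges weakly to the Wiener measure $\mathbb W$.
\end{proposition}

Our method comes from the theory of penalisations. In \cite{NN}, extending a theorem of Najnudel, Roynette and Yor \cite{NRY}, Najnudel and Nikeghbali consider a recurrent diffusion $X$ on $\RR_+$, and decreasing weights $\Gamma_t$ which no longer change after the last visit to a compact set. They prove that $\PP[\Gamma_t]$ is equivalent to a power of $t$ times $\QQ[\Gamma_\infty]$. The $\sigma$-finite measure $\QQ$ is determined by the last zero $g$, through
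$$\QQ[F_s\one_{g\leq s}]=\PP[F_sX_s]$$
for $F_s$ depending on the path up to time $s$. We borrow three ideas from their proof. Paths are split at a last passage time, and the early passages are computed with $\QQ$. Estimates are first proved on average over time, and monotonicity then removes the average. The term which cannot be computed is bounded by a small multiple of the quantity under study, and is absorbed.

Their estimates rest on the Sturm--Liouville equation, and we replace them by two consequences of stationarity. The first one is a last-passage formula of Kac type, with which we construct $V$. The second one is a maximal inequality which is uniform over stopping times. It shows that the surviving paths spend most of their time in typical states.

Several other ingredients are not ours. The counting of records in Lemmas \ref{kac} and \ref{transport} refines that of \cite{AGP}. The resolvent correctors are those of Kipnis and Varadhan \cite{KV} and of \cite{MW}, and changing them at dyadic scales is close in spirit to the half-space corrector of Fischer and Raithel \cite{FR}. Restarting the walk at an intermediate time is an idea of \cite{DW}. The final use of Fatou's lemma with an equality of masses goes back to Bertoin and Doney \cite{BD}.

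Section \ref{setting} contains the assumptions, the main theorem and examples. Section \ref{estimates} gives the estimates on exit times and the construction of $V$. The theorem is proved in Section \ref{proof}.

\section{The general setting}\label{setting}

Throughout the paper, the following assumptions are in force:
\begin{itemize}
\item $U$ is a Markov kernel on a standard Borel space $E$, with an ergodic invariant probability $\nu$;
\item $f\in L^2(\nu)$ is centred and satisfies (MW);
\item the constant $\sigma$ of Proposition \ref{known} is positive.
\end{itemize}
We denote by $(Y_k)_{k\geq0}$ the canonical process on $\Omega:=E^{\mathbb N}$, by $(\FF_k)_{k\geq0}$ its filtration, and by $\theta$ the shift. Under $\PP$ we also use the two-sided stationary chain, and we set $S_{-n}:=-f(Y_0)-\dots-f(Y_{1-n})$. The law of the Brownian meander is denoted by $\MM$. We put
$$c:=\frac1\sigma\sqrt{\frac2\pi},\qquad g^{[a]}:=\sup\{j\geq1,\ S_j\leq a\},$$
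with $\sup\emptyset=0$. The weights which we consider are the following.

\begin{definition}
A family $(\Gamma_n)_{n\geq s}$, adapted to $(\FF_n)$, belongs to the class (C) if there exist real numbers $x$ and $a$ such that $0\leq\Gamma_n\leq\one_{\tau_x>n}$, and such that for all $n\geq k\geq s$,
$$\Gamma_n=\Gamma_k\quad\text{on the event }\{S_j>a\text{ for }k<j\leq n\}.$$
On $\{g^{[a]}<\infty\}$ the sequence $(\Gamma_n)$ is eventually constant, and its limit is denoted by $\Gamma_\infty$.
\end{definition}
\noindent
This is modelled on the class of the same name in \cite{NN}. The basic example is $\Gamma_n=\one_{\tau_x>n}$. It can be multiplied by any $[0,1]$-valued function of the minimum of the walk, of the time spent below a level, or of the first $s$ steps.

\begin{theorem}\label{main}
There exist a Borel set $E_0$ with $\nu(E_0)=1$, which the chain never leaves once in it, a measurable function $V:E_0\times\RR\to\RR_+$, and $\sigma$-finite measures $(\QQ_y)_{y\in E_0}$ on $\Omega$, such that the following holds for every $y\in E_0$.
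\begin{enumerate}
\item The function $V(y,\cdot)$ is nondecreasing, left-continuous and unbounded, and for all $x\in\RR$,
\begin{equation}\label{harm}
V(y,x)=\PP_y\big[V(Y_1,x+S_1)\one_{x+S_1>0}\big].
\end{equation}
\item For all $a\in\RR$, $\QQ_y[g^{[a]}=\infty]=0$, and for all $k\geq0$ and all nonnegative $\FF_k$-measurable $F_k$,
\begin{equation}\label{Qdef}
\QQ_y\big[F_k\one_{g^{[a]}\leq k}\big]=\PP_y\big[F_k\,V(Y_k,S_k-a)\big].
\end{equation}
\item For every family in the class (C), $\sqrt n\,\PP_y[\Gamma_n]\to c\,\QQ_y[\Gamma_\infty]$. In particular, for every $x\in\RR$,
\begin{equation}\label{tail}
\sqrt n\,\PP_y[\tau_x>n]\underset{n\to\infty}{\longrightarrow}c\,V(y,x).
\end{equation}
\item If $V(y,x)>0$, the law of $S^{(n)}$ under $\PP_y[\,\cdot\,|\,\tau_x>n]$ converges weakly to $\MM$.
\end{enumerate}
Moreover, $V(\cdot,x)/x\to1$ in $\nu$-probability as $x\to\infty$, and
\begin{equation}\label{mass}
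\int_E\nu(dy)\int_{-\infty}^0V(y,x)\,dx=\frac{\sigma^2}2.
\end{equation}
The convergence \eqref{tail} also holds in $L^1(\nu\otimes dx)$ on $E\times(-\infty,0]$, and in $L^1(\nu)$ for each $x<0$.
\end{theorem}
\noindent
The class (C) is stable under multiplication by $\one_\Lambda$ for $\Lambda\in\FF_k$, after increasing $s$. Hence, if $\QQ_y[\Gamma_\infty]>0$, then for all $k$ and all $\Lambda\in\FF_k$,
$$\frac{\PP_y[\Gamma_n\one_\Lambda]}{\PP_y[\Gamma_n]}\underset{n\to\infty}{\longrightarrow}\frac{\QQ_y[\Gamma_\infty\one_\Lambda]}{\QQ_y[\Gamma_\infty]}.$$
For $\Gamma_n=\one_{\tau_x>n}$, the limit is the Doob transform of the killed chain by $V$.

\begin{remark}
The theorem applies in the following cases.
\begin{itemize}
\item All nonzero, stationary, ergodic, square-integrable martingale differences, and all functions $f$ with $\sigma>0$ for which Poisson's equation has a solution in $L^2(\nu)$.
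\item The centred logarithm of $\|g_n\cdots g_1v\|$, for independent real invertible matrices of size at least two whose common law is strongly irreducible and proximal, with a finite second logarithmic moment. Benoist and Quint \cite{BQ} prove that Poisson's equation has a continuous solution and that $\sigma>0$. The conclusions hold for almost every direction $v$ with respect to the stationary measure.
\item The sums $\sum_{k\leq n}\eta(R_k)$, where $R$ is the simple random walk on $\mathbb Z^d$, $d\geq3$, and $\eta$ is an independent i.i.d.\ centred scenery of variance one. Here $Y_k$ is the scenery seen from the walker, $\sigma^2\geq1$, and
$$\|Uf+\dots+U^nf\|_2^2=\sum_{1\leq i,j\leq n}\PP[R_{i+j}=0]=O(\sqrt n).$$
The conclusions hold for almost every scenery, although there is no spectral gap.
\end{itemize}
\end{remark}

\begin{remark}
Two features of the statement cannot be improved. First, \eqref{tail} cannot in general be integrated over $y$ when $x>0$. Take $\xi_k=\varepsilon_k\eta_k$, with independent signs $\varepsilon_k$ and an independent stationary ergodic $\{0,1\}$-valued sequence such that $\PP[\eta_1=\dots=\eta_n=0]\geq n^{-1/4}$ for large $n$. Then $\PP[\tau_x>n]\geq n^{-1/4}$ for these $n$.

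Second, for any sequence $b_n\downarrow0$, there is in \cite{PU} an ergodic chain for which the series in (MW) converges after multiplication of its terms by $b_n$, while $S_n/\sqrt n$ is not tight. Formula \eqref{kacf} below uses only stationarity, and it shows that $\sqrt n\int_{-\infty}^0\PP[\tau_x>n]\,dx$ is then unbounded.

On the other hand, we do not obtain rates, local limit theorems, or results for every initial state, and we do not treat the observables of \cite{GQX}, which depend on the future.
\end{remark}

\section{Estimates of exit times}\label{estimates}

The letter $C$ denotes constants depending only on the chain and on $f$. We write
$$p_n(y,x):=\PP_y[\tau_x>n],\qquad h_n(y,x):=\PP_y[(x+S_n)\one_{\tau_x>n}].$$
Both are nondecreasing in $x$. Any set $A$ of full $\nu$-measure contains the set $\{y,\ U^k(y,A)=1\text{ for all }k\geq0\}$, which has full measure and is never left by the chain. We use this fact without further comment.

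Let $\NN$ be the measure $\PP\otimes dx$ on $\Omega\times(-\infty,0]$. On this space we set
$$X_n:=x+S_n,\qquad\tau:=\tau_x,\qquad A_n:=X_n\one_{\tau>n},\qquad\GG_n:=\sigma(x,Y_0,\dots,Y_n).$$
Conditional expectations given $\GG_n$ are computed by the Markov property. For $k\geq0$, let $\mu_k$ be the image of $\one_{\tau>k}\,.\,\NN$ by $(Y_k,X_k)$. Thus $\mu_0$ is the restriction of $\nu\otimes dx$ to $E\times(-\infty,0]$. The first lemma decomposes $\nu\otimes dx$ according to the time elapsed since the last passage below zero.

\begin{lemma}\label{kac}
Let $D_n:=-\min_{0\leq k\leq n}S_{-k}$. For every measurable $\phi\geq0$,
\begin{equation}\label{kacf}
\sum_{k=1}^n\mu_k[\phi]=\PP\Big[\int_0^{D_n}\phi(Y_0,x)\,dx\Big].
\end{equation}
Consequently, $\sum_{k\geq0}\mu_k=\nu\otimes dx$ on $E\times\RR$, and
\begin{equation}\label{totals}
\sqrt n\,\NN[\tau>n]\longrightarrow\frac{c\,\sigma^2}2,\qquad\frac1n\sum_{k=1}^n\NN[A_k]\longrightarrow\frac{\sigma^2}2.
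\end{equation}
\end{lemma}
\begin{proof}
In $\mu_k[\phi]$, take $x'=x+S_k$ as the variable of integration and shift time by $-k$. The conditions $X_0\leq0$ and $X_1,\dots,X_k>0$ become $D_{k-1}<x'\leq D_k$. This proves \eqref{kacf}.

By stationarity, $D_n$ has the law of $S_n-\min_{0\leq k\leq n}S_k$. By Proposition \ref{known}, $D_n/(\sigma\sqrt n)$ converges in law, with its first two moments, to the modulus of a standard Gaussian variable. In particular $D_n$ increases to infinity almost surely, which gives the sum of the $\mu_k$. Taking $\phi=x$ in \eqref{kacf} gives the second limit in \eqref{totals}. Taking $\phi=1$ gives $\sum_{k=1}^n\NN[\tau>k]\sim\sigma\sqrt{2n/\pi}$. Since $\NN[\tau>k]$ is nonincreasing, the first limit follows from the Tauberian theorem for monotone sequences.
\end{proof}
\noindent
The next lemma bounds a functional along a long excursion by its maximum over a window of the same length.

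\begin{lemma}\label{transport}
For $t\geq1$ and nonnegative measurable functions $W$ on $\Omega$ and $w$ on $E$,
\begin{align}
\NN[W\one_{\tau>t}]&\leq Ct^{-1/2}\Big\|\max_{0\leq k<t}W\circ\theta^k\Big\|_2,\label{tr1}\\
\NN[w(Y_\tau)\one_{t<\tau<\infty}]&\leq Ct^{-1/2}\Big\|\max_{0\leq k<t}w(Y_k)\Big\|_2.\label{tr2}
\end{align}
Moreover, $\NN[\,|X_\tau|\one_{1<\tau<\infty}]\leq\|f\|_2^2/2$.
\end{lemma}
\begin{proof}
Integrating in $x$, the left side of \eqref{tr1} equals $\PP[WR]$, where $R:=(\min_{1\leq i\leq t}S_i)^+$. For $0\leq k<t$,
$$R\circ\theta^k\leq\Big(\min_{k<i\leq t}S_i-S_k\Big)^+=\min_{k+1\leq i\leq t}S_i-\min_{k\leq i\leq t}S_i,$$
so that $\sum_{k<t}R\circ\theta^k\leq2S_t^*$. By stationarity and the Cauchy--Schwarz inequality,
$$t\,\PP[WR]=\PP\Big[\sum_{k<t}(WR)\circ\theta^k\Big]\leq2\,\|S_t^*\|_2\,\Big\|\max_{k<t}W\circ\theta^k\Big\|_2.$$
Since $\|S_t^*\|_2\leq C\sqrt t$, this gives \eqref{tr1}.

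On $\{\tau=n\}$ with $n>t$, take $x'=X_n$ as the variable of integration and shift time by $-n$. We obtain the conditions $x'\leq0$, $x'+S_{-j}>0$ for $1\leq j<n$, and $x'+S_{-n}\leq0$. For different $n$ they are incompatible, and they all imply $-R'<x'\leq0$, where $R':=(\min_{1\leq i\leq t}S_{-i})^+$. For $t=1$ we have $R'\leq|f(Y_0)|$, which gives the last assertion. In general, the left side of \eqref{tr2} is at most $\PP[w(Y_0)R']$. For $1\leq k\leq t$,
$$R'\circ\theta^k\leq\min_{0\leq i<k}S_i-\min_{0\leq i\leq k}S_i.$$
These terms add up to at most $S_t^*$, and \eqref{tr2} follows as before.
\end{proof}
\noindent
We now introduce one corrector for each dyadic scale. For $j\geq0$, let
$$\lambda_j:=2^{-j},\qquad\chi_j:=\sum_{k\geq1}(1+\lambda_j)^{-k}U^kf,\qquad d_j:=\chi_j-\chi_{j-1},$$
with $\chi_{-1}:=0$. These functions satisfy
\begin{equation}\label{res}
U(f+\chi_j)=\chi_j+\lambda_j\chi_j.
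\end{equation}

\begin{lemma}\label{corr}
The numbers $\alpha_j:=2^{-j/2}(1+\|\chi_j\|_2+\|\chi_{j-1}\|_2)$ are summable. With $W_j:=\max_{0\leq k\leq2^j}|d_j(Y_k)|$, one has
$$\|W_j\|_2\leq C\,2^{j/2}\alpha_j,\qquad\|d_j(Y_1)-Ud_j(Y_0)\|_2\leq C\alpha_j.$$
\end{lemma}
\begin{proof}
Summation by parts gives $\chi_j=\lambda_j\sum_{n\geq1}(1+\lambda_j)^{-n-1}(Uf+\dots+U^nf)$. Since $\sum_j\lambda_j^{3/2}(1+\lambda_j)^{-n}\leq Cn^{-3/2}$, the summability follows from (MW).

The two bounds are clear for $j=0$. For $j\geq1$, subtracting two instances of \eqref{res} yields
\begin{equation}\label{dj}
(1+\lambda_j-U)\,d_j=\lambda_j\chi_{j-1},
\end{equation}
that is, $d_j=\lambda_j\sum_{i\geq0}(1+\lambda_j)^{-i-1}U^i\chi_{j-1}$. Let
$$\zeta:=\lambda_j\sum_{i\geq0}(1+\lambda_j)^{-i-1}|\chi_{j-1}(Y_i)|,$$
so that $\|\zeta\|_2\leq\|\chi_{j-1}\|_2$. For $k\leq2^j$, we have $|d_j(Y_k)|\leq(1+\lambda_j)^k\,\PP[\zeta\,|\,\FF_k]\leq e\,\PP[\zeta\,|\,\FF_k]$. Doob's inequality gives the first bound. For the second one, \eqref{dj} shows that
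$$\|d_j(Y_1)-Ud_j(Y_0)\|_2^2=\|d_j\|_2^2-\|Ud_j\|_2^2\leq2\|d_j\|_2\,\lambda_j\|\chi_{j-1}-d_j\|_2\leq C\alpha_j^2.\qedhere$$
\end{proof}
\noindent
These estimates are enough to construct the harmonic function.

\begin{proposition}\label{Vprop}
There is a measurable function $V\geq0$ such that for $\nu\otimes dx$-almost every $(y,x)$,
\begin{equation}\label{cesaro}
\frac1m\sum_{t=1}^mh_t(y,x)\underset{m\to\infty}{\longrightarrow}V(y,x)<\infty.
\end{equation}
It satisfies \eqref{mass}, $V(\cdot,x)/x\to1$ in $\nu$-probability, and the first item of Theorem \ref{main} holds for almost every $y$.
\end{proposition}
\begin{proof}
For $n\geq1$, let $j(n):=\lfloor\log_2n\rfloor$ and
$$B_n:=\big(X_n+\chi_{j(n)}(Y_n)\big)\one_{\tau>n}.$$
This variable is $\NN$-integrable, because $\{x\leq0,\ \tau_x>1\}$ has length at most $|S_1|$. We have
$$B_{n+1}=\big(X_{n+1}+\chi_{j(n)}(Y_{n+1})\big)\big(\one_{\tau>n}-\one_{\tau=n+1}\big)+\big(\chi_{j(n+1)}-\chi_{j(n)}\big)(Y_{n+1})\one_{\tau>n+1}.$$
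By \eqref{res}, the conditional expectation given $\GG_n$ of the part containing $\one_{\tau>n}$ is $B_n+\lambda_{j(n)}\chi_{j(n)}(Y_n)\one_{\tau>n}$. Writing $\chi_{j(n)}=\sum_{2^j\leq n}d_j$ in the part containing $\one_{\tau=n+1}$, we get
\begin{equation}\label{quasi}
\sum_{n\geq1}\NN\Big[\big|\NN[B_{n+1}\,|\,\GG_n]-B_n\big|\Big]\leq I_1+I_2+I_3+I_4,
\end{equation}
where
\begin{align*}
I_1&:=\sum_{n\geq1}\lambda_{j(n)}\NN\big[|\chi_{j(n)}(Y_n)|\one_{\tau>n}\big],& I_2&:=\NN\big[|X_\tau|\one_{1<\tau<\infty}\big],\\
I_3&:=\sum_{j\geq0}\NN\big[|d_j(Y_\tau)|\one_{2^j<\tau<\infty}\big],& I_4&:=\sum_{j\geq1}\NN\big[|d_j(Y_{2^j})|\one_{\tau>2^j}\big].
\end{align*}
The term $I_2$ is finite by Lemma \ref{transport}. By \eqref{tr2}, \eqref{tr1} and Lemma \ref{corr}, the terms of index $j$ in $I_3$ and $I_4$ are at most $C2^{-j/2}\|W_j\|_2\leq C\alpha_j$. For $I_1$, apply \eqref{tr1} with $t=2^j$ and $W=2^{-j}\sum_{j(n)=j}|\chi_j(Y_n)|$. The maximum of the shifts of $W$ is at most $2^{-j}\sum_{2^j\leq n<3\cdot2^j}|\chi_j(Y_n)|$, whose norm is at most $2\|\chi_j\|_2$. Hence $I_1\leq C\sum_j\alpha_j$, and \eqref{quasi} is finite.

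It follows that for each $k\geq0$, $\NN[B_n\,|\,\GG_k]$ converges almost everywhere and in $L^1(\NN)$ to a limit $H_k$. The sequence $(H_k)$ is a martingale, and $\NN[|H_k-B_k|]\to0$. The finiteness of $I_1$ means that $\sum_nn^{-1}\NN[|B_n-A_n|]<\infty$. By Kronecker's lemma, both $\NN[|B_n-A_n|]$ and, almost everywhere, $\NN[\,|B_n-A_n|\;|\,\GG_k]$ tend to zero in the Ces\`aro sense. Therefore
$$\NN[A_n\,|\,\GG_k]=h_{n-k}(Y_k,X_k)\one_{\tau>k}$$
converges to $H_k$ almost everywhere in the Ces\`aro sense. So the limit \eqref{cesaro} exists and is finite $\mu_k$-almost everywhere for each $k$, hence $\nu\otimes dx$-almost everywhere by Lemma \ref{kac}. Moreover $H_k=V(Y_k,X_k)\one_{\tau>k}$, and
\begin{equation}\label{HA}
\frac1n\sum_{k=1}^n\NN[|H_k-A_k|]\longrightarrow0.
\end{equation}
Since $\NN[H_k]=\mu_0[V]$ for all $k$, \eqref{HA} and \eqref{totals} give \eqref{mass}.

Since $h_t$ is nondecreasing in $x$, we can modify $V$ on a null set so that $V(y,\cdot)$ is finite, nondecreasing and left-continuous. The martingale property gives \eqref{harm} $\mu_k$-almost everywhere for each $k$, hence almost everywhere. Both sides of \eqref{harm} are left-continuous in $x$, the right side by monotone convergence. So for almost every $y$, it holds for all $x$.

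Finally, \eqref{HA} and \eqref{kacf} show that $n^{-1}\int_0^{D_n}|V(Y_0,x)-x|\,dx\to0$ in $L^1(\PP)$. Take $n=\lceil KL^2\rceil$, where $K$ is so large that $\PP[D_n<2L]$ is as small as we wish for large $L$. We deduce that $L^{-2}\int_0^{2L}|V(Y_0,x)-x|\,dx\to0$ in probability as $L\to\infty$. By monotonicity, $V(Y_0,L)/L\to1$ in probability. In particular $V(y,\cdot)$ is unbounded for almost every $y$.
\end{proof}
\noindent
To obtain estimates from a fixed initial state, we need a maximal inequality. For nonnegative $\phi\in L^1(\nu)$, let
$$\phi^*(y):=\sup_T\ \frac1{\PP_y[T]}\,\PP_y\Big[\sum_{0\leq k<T}\phi(Y_k)\Big],$$
where $T$ runs over all bounded stopping times with $T\geq1$. The next lemma is a form of Hopf's inequality, and its proof is Garsia's \cite{Ga}.

\begin{lemma}\label{hopf}
For all $\epsilon>0$, $\nu[\phi^*>\epsilon]\leq\nu[\phi]/\epsilon$.
\end{lemma}
\begin{proof}
Let $u_n(y)$ be the supremum of $\PP_y[\sum_{k<T}(\phi(Y_k)-\epsilon)]$ over stopping times $0\leq T\leq n$. By backward induction, $u_0=0$ and $u_{n+1}=(\phi-\epsilon+Uu_n)^+$. The functions $u_n$ are integrable and increase with $n$, and $\{\phi^*>\epsilon\}=\bigcup_n\{u_n>0\}$. On $\{u_n>0\}$, we have $u_n\leq\phi-\epsilon+Uu_n$. Integrating over this set and using $\nu[Uu_n]=\nu[u_n]$ gives $\epsilon\,\nu[u_n>0]\leq\nu[\phi]$.
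\end{proof}
\noindent
We mostly apply the definition of $\phi^*$ with $T=\tau_x\wedge n$. With $Z_n(y,x):=\sum_{0\leq t<n}p_t(y,x)$, it reads
\begin{equation}\label{occ}
\sum_{0\leq t<n}\PP_y\big[\phi(Y_t)\one_{\tau_x>t}\big]\leq\phi^*(y)\,Z_n(y,x).
\end{equation}
The last estimate of this section is a variant of the maximal bounds used in \cite{CM}.

\begin{lemma}\label{rho}
The function $\rho(y):=\sup_{n\geq1}n^{-3/4}\,\PP_y[(S_n^*)^{3/2}]$ is $\nu$-integrable.
\end{lemma}
\begin{proof}
Fix $J\geq0$. By \eqref{res},
$$M_k:=S_k+\chi_J(Y_k)-\chi_J(Y_0)-\lambda_J\sum_{i<k}\chi_J(Y_i)$$
is a martingale, and $S^*_{2^J}\leq\max_{k\leq2^J}|M_k|+3\max_{k\leq2^J}|\chi_J(Y_k)|$. Its increments satisfy $|M_{s+1}-M_s|\leq\beta\circ\theta^s$, where
$$\beta:=|f(Y_1)-Uf(Y_0)|+\sum_{j\geq0}|d_j(Y_1)-Ud_j(Y_0)|$$
belongs to $L^2(\PP)$ by Lemma \ref{corr}.

Let $j\leq J$. If $2^j<k\leq2^J$, then $|d_j(Y_k)|\leq W_j\circ\theta^s$ for the $2^j$ indices $s\in[k-2^j,k-1]$. Hence
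$$\max_{k\leq2^J}d_j(Y_k)^2\leq W_j^2+2^{-j}\sum_{s<2^J}W_j^2\circ\theta^s.$$
The variable $G:=\sum_j\alpha_j^{-1}2^{-j}W_j^2$ is integrable by Lemma \ref{corr}. By the Cauchy--Schwarz inequality with weights $\alpha_j$,
$$\max_{k\leq2^J}\chi_J(Y_k)^2\leq C\Big(2^JG+\sum_{s<2^J}G\circ\theta^s\Big).$$
Put $\phi(y):=\PP_y[\beta^2+G]$. Doob's inequality now gives $\PP_y[(S^*_{2^J})^2]\leq C\,2^J\phi^*(y)$ for almost every $y$. So $\rho\leq C(\phi^*)^{3/4}$, which is integrable by Lemma \ref{hopf}.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We first prove an upper bound and a lower bound, by restarting the walk at a time $t$ and averaging over $t$. We then construct $\QQ_y$, and conclude by splitting at the last passage time.

For a continuous function $\Psi:\mathcal C([0,1])\to[0,1]$ and $u>0$, let
$$q_n^\Psi(y,x):=\PP_y\big[\Psi(S^{(n)})\one_{\tau_x>n}\big],\qquad\bar q^{\,\Psi}(u):=\mathbb W\big[\Psi(w)\one_{\min w>-u}\big].$$
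By the reflection principle, $\bar q^{\,1}(u)\leq\sqrt{2/\pi}\,u$, and the two sides are equivalent as $u\to0$. Durrett, Iglehart and Miller \cite{DIM} prove that $\mathbb W[\,\cdot\,|\,\min w>-u]$ converges weakly to $\MM$ as $u\to0$. Hence
\begin{equation}\label{dim}
\bar q^{\,\Psi}(u)/u\underset{u\to0}{\longrightarrow}\sqrt{2/\pi}\ \MM[\Psi].
\end{equation}
By Proposition \ref{known}, for almost every $y$,
$$e_n^\Psi(y):=\sup_{x>0}\Big|q_n^\Psi(y,x)-\bar q^{\,\Psi}\Big(\frac x{\sigma\sqrt n}\Big)\Big|\underset{n\to\infty}{\longrightarrow}0.$$
Indeed, the functions involved are monotone in $x$, and the limit is continuous on $[0,\infty]$ and vanishes at zero. The functions $\delta_n^\Psi:=(\sup_{k\geq n}e_k^\Psi)^*$ decrease with $n$, and tend to zero in probability by Lemma \ref{hopf}. So they tend to zero almost everywhere. By \eqref{occ},
\begin{equation}\label{err}
\sum_{t=1}^m\PP_y\big[e_n^\Psi(Y_t)\one_{\tau_x>t}\big]\leq\delta_n^\Psi(y)\,Z_{m+1}(y,x).
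\end{equation}
The first step is the absorption argument.

\begin{lemma}\label{upper}
For almost every $(y,x)$, $Z_n(y,x)=O(\sqrt n)$ and $\limsup\sqrt n\,p_n(y,x)\leq cV(y,x)$.
\end{lemma}
\begin{proof}
Fix $(y,x)$ such that \eqref{cesaro} holds and $\delta_n:=\delta_n^1(y)\to0$, and omit it from the notation. For $1\leq t\leq m$, the Markov property gives
$$p_{n+m}\leq p_{n+t}=\PP_y\big[p_n(Y_t,x+S_t)\one_{\tau_x>t}\big]\leq\frac{c\,h_t}{\sqrt n}+\PP_y\big[e_n^1(Y_t)\one_{\tau_x>t}\big].$$
Averaging over $t$ and using \eqref{err}, we obtain
\begin{equation}\label{self}
p_{n+m}\leq\frac c{\sqrt n}\cdot\frac1m\sum_{t=1}^mh_t+\frac{\delta_nZ_{m+1}}m.
\end{equation}
Let $K$ be an upper bound for the Ces\`aro means of $h_t$, and take $m=n$. Then
$$Z_{4n}\leq Z_{2n}+2n\,p_{2n}\leq(1+2\delta_n)Z_{2n}+2cK\sqrt n.$$
Since $1+2\delta_n\to1<\sqrt2$, the sequence $2^{-i/2}Z_{2^i}$ is bounded, so $Z_n=O(\sqrt n)$.

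Now take $m=\lceil\epsilon n\rceil$ in \eqref{self}. The last term is $o(n^{-1/2})$. Since $p_n$ is nonincreasing, $\limsup\sqrt n\,p_n\leq\sqrt{1+\epsilon}\;cV$, and $\epsilon>0$ is arbitrary.
\end{proof}
\noindent
The lower bound requires the following uniform integrability.

\begin{lemma}\label{moment}
For almost every $(y,x)$, $\PP_y[(S_t^*)^{3/2}\one_{\tau_x>t}]=O(t^{1/4})$.
\end{lemma}
\begin{proof}
Let $O_i:=\max_{2^i\leq k\leq2^{i+1}}|S_k-S_{2^i}|$. For each $0\leq s<2^i$, we have $O_i\leq2S^*_{2^{i+1}}\circ\theta^s$. We apply the Markov property at time $s$, average over $s$, and use \eqref{occ}:
$$\PP_y\big[O_i^{3/2}\one_{\tau_x>2^i}\big]\leq C\,2^{3i/4}\,2^{-i}\sum_{s<2^i}\PP_y\big[\rho(Y_s)\one_{\tau_x>s}\big]\leq C\,2^{-i/4}\rho^*(y)Z_{2^i}(y,x).$$
This is $O(2^{i/4})$ for almost every $(y,x)$, by Lemmas \ref{hopf}, \ref{rho} and \ref{upper}. Now
$$S_t^*\one_{\tau_x>t}\leq|S_1|+\sum_{2^i\leq t}O_i\one_{\tau_x>2^i}.$$
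By Minkowski's inequality, the norm of the left side in $L^{3/2}(\PP_y)$ is $O(t^{1/6})$.
\end{proof}

\begin{lemma}\label{lower}
Let $\Psi:\mathcal C([0,1])\to[0,1]$ be Lipschitz. For almost every $y$, and for all $x\in\RR$,
$$\liminf_{n\to\infty}\sqrt n\,q_n^\Psi(y,x)\geq c\,V(y,x)\,\MM[\Psi].$$
\end{lemma}
\begin{proof}
Since $q_n^\Psi$ is nondecreasing in $x$ and $V$ is left-continuous, it is enough to treat almost every $(y,x)$. Let $L$ be the Lipschitz constant of $\Psi$. For rational $\eta\in(0,1)$, define
$$\Psi_\eta(w):=\Big(\Psi(w)-L\eta-L\sup_{|v-v'|\leq\eta}|w(v)-w(v')|\Big)^+.$$
These functions are continuous and increase to $\Psi$ as $\eta\downarrow0$. Fix $\eta$ and $0<\kappa<\MM[\Psi_\eta]$; if $\MM[\Psi]=0$, there is nothing to prove. By \eqref{dim}, there is $\eta'\in(0,\eta]$ such that $\bar q^{\,\Psi_\eta}(u)\geq\kappa\sqrt{2/\pi}\,u$ for $0<u\leq2\eta'$.

Let $0<\epsilon<\eta$, $m:=\lceil\epsilon n\rceil$ and $1\leq t\leq m$, and put
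$$\Lambda_t:=\{\tau_x>t,\ S_t^*\leq\eta'\sigma\sqrt n\}.$$
Take $n$ so large that $m\leq\eta n$ and $|x|\leq\eta'\sigma\sqrt n$. On $\Lambda_t$, the uniform distance between $S^{(n)}$ and $w:=S^{(n)}\circ\theta^t$ is at most $\eta+\sup_{|v-v'|\leq\eta}|w(v)-w(v')|$. Hence $\Psi(S^{(n)})\geq\Psi_\eta(w)$ on this event. Since $\tau_x>n+t$ implies $\tau_x>n$, the Markov property gives
\begin{align*}
q_n^\Psi(y,x)&\geq\PP_y\big[q_n^{\Psi_\eta}(Y_t,x+S_t)\one_{\Lambda_t}\big]\\
&\geq\frac{c\,\kappa}{\sqrt n}\,\PP_y\big[(x+S_t)\one_{\Lambda_t}\big]-\PP_y\big[e_n^{\Psi_\eta}(Y_t)\one_{\tau_x>t}\big].
\end{align*}
On $\{\tau_x>t\}\setminus\Lambda_t$, we have $x+S_t\leq2S_t^*\leq2(\eta'\sigma\sqrt n)^{-1/2}(S_t^*)^{3/2}$. By Lemma \ref{moment},
$$\PP_y\big[(x+S_t)\one_{\Lambda_t}\big]\geq h_t(y,x)-K(m/n)^{1/4},$$
where $K$ depends on $y$, $x$ and $\eta'$, but not on $\epsilon$, $t$ or $n$. We average over $t$. By \eqref{err} and Lemma \ref{upper}, the error term contributes $o(n^{-1/2})$. Thus \eqref{cesaro} yields
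$$\liminf\sqrt n\,q_n^\Psi(y,x)\geq c\,\kappa\,\big(V(y,x)-K\epsilon^{1/4}\big).$$
Let successively $\epsilon\downarrow0$, $\kappa\uparrow\MM[\Psi_\eta]$ and $\eta\downarrow0$.
\end{proof}
\noindent
The next step is the construction of the $\sigma$-finite measure.

\begin{proposition}\label{Qprop}
For almost every $y$, there is a $\sigma$-finite measure $\QQ_y$ which satisfies the second item of Theorem \ref{main}.
\end{proposition}
\begin{proof}
For $b\geq0$, let
$$r_k(y,x,b):=\PP_y\Big[\big(V(Y_k,x+S_k)-V(Y_k,x+S_k-b)\big)\one_{\tau_x>k}\Big].$$
We first show that for almost every $y$,
\begin{equation}\label{r}
r_k(y,x,b)\underset{k\to\infty}{\longrightarrow}0\qquad\text{for all }x\in\RR,\ b\geq0.
\end{equation}
By \eqref{harm}, the first term in $r_k$ is a martingale and the second one is a submartingale, so $r_k$ is nonincreasing in $k$. Under $\NN$, split according to the last index $j\leq k$ with $X_j\leq b$. By \eqref{harm} and Lemma \ref{kac},
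\begin{align*}
\NN\big[V(Y_k,X_k-b)\one_{\tau>k}\big]&=\sum_{j=0}^k\NN\big[V(Y_j,X_j-b)\one_{X_j\leq b}\one_{\tau>j}\big]\\
&\underset{k\to\infty}{\longrightarrow}\int_E\nu(dy)\int_{-\infty}^bV(y,x-b)\,dx=\mu_0[V].
\end{align*}
Also $\NN[V(Y_k,X_k)\one_{\tau>k}]=\mu_0[V]<\infty$ for all $k$. Hence, for each $j$,
$$\mu_j[r_k(\cdot,\cdot,b)]=\mu_0[r_{j+k}(\cdot,\cdot,b)]\underset{k\to\infty}{\longrightarrow}0.$$
So $r_k(y,x,b)\to0$ for almost every $(y,x)$ and all integers $b$. Since $r_k(y,x,b)\leq r_k(y,x',b')$ whenever $x'\geq x$ and $b'\geq b+x'-x$, we obtain \eqref{r}.

By \eqref{harm} and Kolmogorov's theorem, there is a finite measure $\QQ_{y,x}$ on $\Omega$ whose density with respect to $\PP_y$ on $\FF_k$ is $V(Y_k,x+S_k)\one_{\tau_x>k}$. It has mass $V(y,x)$, it is carried by $\{\tau_x=\infty\}$, and it increases with $x$. For $x\leq x'$,
$$\QQ_{y,x'}[\tau_x>k]\leq V(y,x)+r_k(y,x',x'-x).$$
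Letting $k\to\infty$ and comparing masses, we get
\begin{equation}\label{cons}
\one_{\tau_x=\infty}\,.\,\QQ_{y,x'}=\QQ_{y,x}.
\end{equation}
The increasing limit $\QQ_y:=\lim_{x\to\infty}\QQ_{y,x}$ is therefore $\sigma$-finite.

From the form of the densities, $\QQ_{y,x}[F_k\,(F\circ\theta^k)]=\PP_y[F_k\one_{\tau_x>k}\,\QQ_{Y_k,x+S_k}[F]]$ for all $F\geq0$. Together with \eqref{cons}, this gives, for $x\geq-a$,
$$\QQ_{y,x}\big[F_k\one_{g^{[a]}\leq k}\big]=\PP_y\big[F_k\one_{\tau_x>k}V(Y_k,S_k-a)\big].$$
Letting $x\to\infty$ gives \eqref{Qdef}. For $F_k=1$, the right side equals $V(y,x)-r_k(y,x,x+a)$, which tends to the total mass of $\QQ_{y,x}$. Hence $g^{[a]}$ is finite $\QQ_{y,x}$-almost everywhere for all large $x$, and so $\QQ_y$-almost everywhere.
\end{proof}
\noindent
We can now finish the proof of Theorem \ref{main}. Choose a countable family of Lipschitz functions from $\mathcal C([0,1])$ to $[0,1]$ which determines weak convergence, contains the constant $1$, and is stable under $\Psi\mapsto1-\Psi$. Let $E_0$ be a set of full measure, never left by the chain, with the following properties. For $y\in E_0$, the conclusions of Propositions \ref{Vprop} and \ref{Qprop} hold, Lemma \ref{lower} holds for every $\Psi$ in the family, and Lemma \ref{upper} holds for Lebesgue-almost every $x$. The first two items of the theorem are then proved.

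Fix $y\in E_0$ and a family $(\Gamma_n)$ in the class (C), with parameters $s$, $x$ and $a$. For $n\geq k\geq s$, we keep only the paths which stay above $a$ after time $k$:
$$\PP_y[\Gamma_n]\geq\PP_y\big[\Gamma_k\,p_{n-k}(Y_k,S_k-a)\big]\geq\PP_y\big[\Gamma_k\,p_n(Y_k,S_k-a)\big].$$
By Fatou's lemma, Lemma \ref{lower} and \eqref{Qdef},
$$\liminf\sqrt n\,\PP_y[\Gamma_n]\geq c\,\QQ_y\big[\Gamma_k\one_{g^{[a]}\leq k}\big]=c\,\QQ_y\big[\Gamma_\infty\one_{g^{[a]}\leq k}\big].$$
Since $g^{[a]}$ is finite $\QQ_y$-almost everywhere, letting $k\to\infty$ gives
\begin{equation}\label{fatou}
\liminf\sqrt n\,\PP_y[\Gamma_n]\geq c\,\QQ_y[\Gamma_\infty].
\end{equation}
Choose $x'\geq x$ such that Lemma \ref{upper} holds at $(y,x')$. The family $\Gamma_n':=\one_{\tau_{x'}>n}-\Gamma_n$ is in the class (C), after increasing $a$ if necessary, so it also satisfies \eqref{fatou}. By \eqref{Qdef} with $k=0$, $\QQ_y[\tau_{x'}=\infty]=V(y,x')$. Therefore
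$$\limsup\sqrt n\,\PP_y[\Gamma_n+\Gamma_n']\leq c\,V(y,x')=c\,\QQ_y[\Gamma_\infty+\Gamma_\infty']<\infty.$$
Both lower bounds must then be limits. This proves the third item, and \eqref{tail} for every $x$.

In the same way, Lemma \ref{lower} applied to $\Psi$ and to $1-\Psi$, combined with \eqref{tail}, gives $\sqrt n\,q_n^\Psi(y,x)\to c\,V(y,x)\,\MM[\Psi]$ for every $\Psi$ in our family. This is the fourth item.

It remains to prove convergence in $L^1$. By \eqref{totals} and \eqref{mass}, $\mu_0[\sqrt n\,p_n]\to c\,\mu_0[V]$. Scheff\'e's lemma then shows that \eqref{tail} holds in $L^1(\mu_0)$. For $x<0$,
$$\sqrt n\,p_n(y,x)\leq\frac1{|x|}\int_x^0\sqrt n\,p_n(y,u)\,du,$$
and the right side converges in $L^1(\nu)$. The left side is therefore uniformly integrable, and \eqref{tail} holds in $L^1(\nu)$. Theorem \ref{main} is proved.

\end{document}
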